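\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}

\def\Z{\mathbb{Z}}
\def\P{\mathbb{P}}
\def\E{\mathbb{E}}
\def\S{\mathbb{S}}
\def\CC{\mathcal{C}}
\def\CF{\mathcal{F}}
\def\CG{\mathcal{G}}
\def\CH{\mathcal{H}}
\def\CP{\mathcal{P}}
\def\M{\mathsf{M}}
\def\eps{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\mix}{mix}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}

\title{Macroscopic Cycles of Mallows Permutations\\ in Three and More Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the Mallows model on a box in $\Z^d$. It gives a permutation $\pi$ of the vertices the weight $q^{|\pi|}$, where $|\pi|$ is the least number of transpositions of neighbouring vertices whose product is $\pi$.

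We prove that the model has a phase transition in every dimension $d\ge3$. For small $q$ the cycle lengths have exponential tails, while for every fixed $q$ close to $1$ most vertices lie on cycles whose length is proportional to the volume. When the box grows and $q\to1$, however slowly, the normalized cycle lengths converge to the Poisson-Dirichlet law. This answers, for $d\ge3$, a question of Gladkich and Peled.

The results on long cycles are universal. They hold for every probability measure whose weights change by a factor close to $1$ under each adjacent transposition, with no assumption of locality, symmetry or reflection positivity. The proof is a multi-scale induction carried out over this whole class of measures.
\end{abstract}

\section{Introduction}

In a uniformly random permutation of $n$ points, most points lie on cycles whose length is of order $n$, and the ordered cycle lengths, divided by $n$, converge to the Poisson-Dirichlet law with parameter one. A basic prediction on spatial random permutations is that such cycles survive a weak bias towards the identity in a geometry of dimension at least three, even if the bias stays fixed as the volume grows. We prove this for the Mallows model, and show that the conclusion depends only on the weakness of the bias.

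Let $\Lambda=\{0,\ldots,L-1\}^d$ and let $\S_\Lambda$ be its permutation group. An \emph{adjacent transposition} exchanges two nearest neighbours of $\Lambda$. Write $|\pi|$ for the least number of adjacent transpositions whose product is $\pi$. The Mallows distribution with parameter $0<q\le1$ is
\[
  \mu_{\Lambda,q}[\pi]:=\frac{q^{|\pi|}}{Z_{\Lambda,q}},\qquad \pi\in\S_\Lambda .
\]
For $d=1$ the exponent counts inversions and this is the distribution of Mallows \cite{M57}. Gladkich and Peled \cite{GP18} showed that the cycle of a given point then has expected length of order $\min\{(1-q)^{-2},L\}$, and that the Poisson-Dirichlet law appears when $(1-q)^2L\to0$. They defined the model on a general graph and asked about its long cycles, singling out boxes in $\Z^d$ with $d\ge2$ \cite[Section 5]{GP18}. Their analysis rests on an exact sampling algorithm, of which no analogue is known in higher dimensions. Moreover, $|\pi|$ is the optimal value of the token swapping problem, which is NP-hard on general graphs \cite{MNO16}, and no expression for it as a sum of local terms is known on a box. We are not aware of earlier results on the long cycles of this model for $d\ge2$.

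\smallskip
{\bf Notation:} We write $\CC_x$ for the cycle of $x$ and $\ell_1\ge\ell_2\ge\ldots$ for the cycle lengths, followed by zeros. The sequence $\xi_1\ge\xi_2\ge\ldots$ has the Poisson-Dirichlet law with parameter one.

\begin{theorem}[Phase Transition]\label{thm:transition}
Let $d\ge3$ and $\pi\sim\mu_{\Lambda,q}$.
\begin{enumerate}
\item[(i)] There is $q_0>0$ such that if $q\le q_0$ then $\P[|\CC_x|>m]\le e^{-m}$ for all $L$, all $x\in\Lambda$ and all integers $m\ge1$.
\item[(ii)] For each $0<\delta<1$ there are $q_1<1$, $c>0$ and $L_0$ such that if $q\ge q_1$ and $L\ge L_0$ then, for all $0<a\le\delta/16$,
\[
 \P\big[\text{more than $\delta L^d$ vertices lie on cycles of length at most $aL^d$}\big]\le e^{-c/a}.
\]
\end{enumerate}
\end{theorem}

The threshold $q_1$ does not depend on $L$, in contrast with the one-dimensional case. In infinite volume this produces infinite cycles, see Corollary~\ref{cor:infinite}. Our next result identifies the law of the long cycles as $q\to1$, with no condition relating $q$ to $L$.

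\begin{theorem}[Poisson-Dirichlet Law]\label{thm:pd}
Let $d\ge3$ and $\pi\sim\mu_{\Lambda,q_L}$, where $q_L\to1$. Then $L^{-d}(\ell_1,\ell_2,\ldots)$ converges in distribution to $(\xi_1,\xi_2,\ldots)$ as $L\to\infty$.
\end{theorem}

The statements on long cycles use a single property of the model. Call a probability measure $\mu$ on $\S_\Lambda$ \emph{$\gamma$-smooth} if
\[
  \mu[\pi\circ\tau]\le e^{\gamma}\mu[\pi]\quad\text{for every $\pi\in\S_\Lambda$ and every adjacent transposition $\tau$.}
\]
The Mallows distribution is $\log(1/q)$-smooth.

\begin{theorem}[Universality]\label{thm:universal}
For every $d\ge3$ and $\delta>0$ there are $\gamma>0$ and $L_0$ such that the following holds. If $L\ge L_0$ and the law of $\pi$ is $\gamma$-smooth, then $\pi$ can be coupled with $(\xi_i)$ so that
\[
  \E\sum_{i\ge1}\Big|\frac{\ell_i}{L^d}-\xi_i\Big|\le\delta .
\]
\end{theorem}

The energy $-\log\mu$ may thus be any function with a small Lipschitz constant on the Cayley graph of adjacent transpositions. It may involve interactions of any range and order, break every symmetry, or favour long jumps. The bound of Theorem~\ref{thm:transition}(ii) holds in the same generality. The order of the quantifiers cannot be improved: the Ewens measure with parameter $e^\gamma$ is $\gamma$-smooth, and its limit is the Poisson-Dirichlet law with parameter $e^\gamma$.

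\subsection{The Induction on Scales}

We divide space into small blocks of a fixed size. The goal is to show that every union of cycles has nearly the same density in most blocks. The global cycle structure then agrees with the one seen inside a block, where the permutation is almost uniform.

Two statements are proved together, by induction on $j$, for cubes with side of order $2^j$ and times of order $6^j$. The first, \emph{equidistribution}, says that a set which is nearly invariant over such times has nearly constant density in most cubes. The second, \emph{no return}, says that an orbit is unlikely to come back to its initial block within such a time. The number $6$ exceeds the diffusive value $4$ and is smaller than the volume factor $2^d$, which is how the dimension enters.

Each step of the induction makes errors of constant size, and the difficulty is to keep them from accumulating. We therefore prove both statements for all measures in a class, and on arbitrary unions of cubes. The class is preserved by first-return maps and, up to a summable loss, by exponential tilting. This turns equidistribution with a constant error into a large deviation bound whose rate grows geometrically with the scale.

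Several ingredients come from elsewhere. Equidistribution is a two-block estimate in the spirit of Guo, Papanicolaou and Varadhan \cite{GPV88}. The tilting lemma is a form of the Herbst argument \cite{L01}. We use Calder\'on--Zygmund stopping times as in the John--Nirenberg inequality \cite{JN61}, and the level-set argument behind Cheeger's inequality. Our passage to a random subset of blocks was suggested by the randomized elimination of Kyng and Sachdeva \cite{KS16}. Splitting and merging cycles by transpositions is central to the work of Schramm \cite{S05}.

\subsection{Relation with other models}

\subsubsection{The Interchange Process}
T\'oth \cite{T93} conjectured that the interchange process on $\Z^d$, $d\ge3$, has infinite cycles at large times. Elboim and Sly \cite{ES22} proved this for $d\ge5$ by a multi-scale analysis of the cyclic random walk, and Schramm \cite{S05} obtained the Poisson-Dirichlet law on the complete graph. The related problem of spontaneous magnetization in the quantum Heisenberg ferromagnet is treated in the recent preprint \cite{O26}. These models are built from independent clocks, a structure which the Mallows model lacks.

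\subsubsection{Permutations Weighted by Their Jumps}
For the ideal Bose gas, where the positions of the points are averaged over, macroscopic cycles are understood through exact formulas \cite{Su02,BU11}. On the lattice, reflection positivity yields long-range order in the work of Taggi \cite{Ta19}. Klippel, Taggi and Wu \cite{KTW26} extended that approach to reflection positive jump weights of arbitrary range on the torus, obtaining macroscopic cycles for bipartite weights under a Green function condition.

The measure proportional to $\exp(-\frac1W\sum_x|\pi(x)-x|)$ is $\frac2W$-smooth, so Theorem~\ref{thm:universal} gives macroscopic cycles for it at every large fixed band width $W$ when $d\ge3$. For this prediction, and its analogy with random band matrices, see Fyodorov and Muirhead \cite{FM21} and Drogin and Hern\'andez \cite{DH26}. Numerical evidence for the Poisson-Dirichlet law in lattice models is given in \cite{GLU12}.

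\subsection{Reader's Guide}
Section~\ref{sec:prelim} fixes the parameters and defines the class of measures. Section~\ref{sec:induction} contains the induction. The initial scales are treated in Section~\ref{sec:initial}, the large deviation bound in Section~\ref{sec:rough}, and the two inductive steps in Sections~\ref{sec:E} and~\ref{sec:R}. The theorems above are deduced in Section~\ref{sec:main}, and open questions are collected in Section~\ref{sec:discussion}.

\section{Notation and Preliminaries}\label{sec:prelim}

\noindent$\bullet$ The dimension $d\ge3$ is fixed. The letter $C$ denotes constants depending only on $d$, and $x\lesssim y$ means $x\le Cy$.

\smallskip\noindent$\bullet$ Sets are identified with their indicators. For functions on a finite set $V$ we write $\|f\|_V=\sum_{x\in V}|f(x)|$ and $\langle f,g\rangle_V=\sum_{x\in V}f(x)g(x)$, omitting $V$ when it is clear. The Euclidean norm is $\|f\|_2$, and $f_P$ is the average of $f$ over a set $P$. For $\pi\in\S_V$ put
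\[
  \nabla_\pi(f):=\sum_{x\in V}|f(\pi x)-f(x)|.
\]

\noindent$\bullet$ For $W\subseteq V$, the \emph{induced permutation} $\pi_W$ sends $x\in W$ to the first of $\pi x,\pi^2x,\ldots$ which lies in $W$. The permutation $\pi\circ(x\,y)$ exchanges the images of $x$ and $y$, so
\begin{equation}\label{eq:induce}
 (\pi\circ(x\,y))_W=\pi_W\circ(x\,y)\quad\text{for $x,y\in W$},\qquad\text{and}\qquad \nabla_{\pi_W}(f|_W)\le\nabla_\pi(f).
\end{equation}

\noindent$\bullet$ We choose parameters in the following order:
\[
  \theta\ \text{small},\qquad s\ \text{large},\qquad \sigma\ \text{small},\qquad \eps\ \text{small},\qquad r\ \text{large},\qquad j_0\ \text{large}.
\]
Each is positive and sufficiently small or large in terms of $d$ and its predecessors, and $s,r,j_0$ are integers. Set
\begin{gather*}
 \beta:=\theta^2/400,\qquad K:=2^s,\qquad t:=5^s,\qquad b:=r^d,\qquad R:=2^{j_0}r,\\
 v_j:=2^{dj}b,\qquad k_j:=6^jt,\qquad \eps_j:=(1+0.9^j)\eps .
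\end{gather*}
Note that $s^2K/\sqrt t\to0$ as $s\to\infty$, and that $d\ge3$ gives
\begin{equation}\label{eq:dimension}
  b\,k_j/v_j\le t\,(3/4)^j .
\end{equation}

\noindent$\bullet$ A \emph{$j$-cube} is a translate of $\{0,\ldots,2^jr-1\}^d$ by a vector of $r\Z^d$. It has volume $v_j$. The $0$-cubes are called \emph{blocks}. Repeated halving divides a $j$-cube into \emph{dyadic} $i$-cubes, $0\le i\le j$. A \emph{$j$-system} $V$ is a finite family of disjoint $j$-cubes. We identify it with its union, so that $|V|$ is its volume, and write $\#V$ for the number of its cubes. A \emph{subcube} of $V$ is an $i$-cube contained in one of these cubes.

\smallskip\noindent$\bullet$ The operators $A$ and $A_V$ average a function over blocks and over the cubes of $V$, respectively. For a cube $P$ and a set $X\subseteq V$ put
\[
 \osc_P(X):=\|AX-X_P\|_P,\qquad \osc_V(X):=\|AX-A_VX\|_V,\qquad \mix(X):=\|X-AX\|_V .
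\]
Thus $b\cdot\mix(X)$ counts the ordered pairs $x,y$ in a common block with $X(x)\ne X(y)$.

\begin{definition}
A probability measure $\mu$ on $\S_V$ is \emph{$\alpha$-regular} for the system $V$ if $\mu[\pi\circ(x\,y)]\le e^\alpha\mu[\pi]$ for all $\pi$ and all $x,y$ in the same cube of $V$ with $|x-y|_\infty<R$.
\end{definition}

Nothing is assumed about the lengths of the jumps, or about how the cubes are connected by $\pi$. Given a system $Z$ of subcubes of $V$, let $\CF_Z$ be the $\sigma$-algebra generated by the coset $\pi\circ\prod_{P\in Z}\S_P$. It records $\pi$ outside $Z$ and the sets $\pi(P)$, $P\in Z$. A transposition within a cube of $Z$ preserves this coset, so \eqref{eq:induce} gives the following.

\begin{fact}\label{fact:induce}
If the law of $\pi$ is $\alpha$-regular for $V$, then the law of $\pi_Z$ is $\alpha$-regular for $Z$, both unconditionally and conditionally on $\CF_Z$.
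\end{fact}

A function $F$ on $\S_V$ is \emph{$M$-Lipschitz} if $|F(\pi\circ\tau)-F(\pi)|\le M$ for all $\pi$ and all transpositions $\tau$.

\begin{lemma}[Tilting]\label{lem:tilt}
Let $\mu$ be $\alpha$-regular, let $F$ be $M$-Lipschitz and let $\alpha'>0$. Suppose that $\E_\nu F\le a$ for every $(\alpha+\alpha')$-regular $\nu$ with the same support as $\mu$. Then
\[
 \E_\mu\exp\big(\alpha'(F-a)/M\big)\le1 .
\]
If each of the pairs $(F_1,a_1),\ldots,(F_n,a_n)$ satisfies these assumptions, then
\[
 \E_\mu\max_i(F_i-a_i)\le M\log n/\alpha'.
\]
The same holds with `smooth' in place of `regular'.
\end{lemma}
\begin{proof}
Put $\lambda=\alpha'/M$. The probability measure $\nu$ proportional to $e^{\lambda F}\mu$ is $(\alpha+\alpha')$-regular, so $1/\E_\mu e^{\lambda F}=\E_\nu e^{-\lambda F}\ge e^{-\lambda a}$ by Jensen's inequality. For the second claim, bound the maximum by $\lambda^{-1}\log\sum_ie^{\lambda(F_i-a_i)}$ and use Jensen's inequality again.
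\end{proof}

\section{Equidistribution and Return Times}\label{sec:induction}

Let $T(x)$ be the least $a\ge1$ for which $\pi^ax$ lies in the block of $x$. For $j\ge j_0$ put $\sigma_j:=\sigma/2+\sum_{j_0<i\le j}i^{-2}$, so that $\sigma_j\le\sigma$. Each of the next two statements is understood to hold for \emph{every} $j$-system $V$ and \emph{every} $\eps_j$-regular measure on $\S_V$:
\begin{gather}
 \E\max_{X\subseteq V}\big(\osc_V(X)-k_j\nabla_\pi(X)\big)\le\theta|V|,\tag{$\mathrm E_j$}\\
 \P[T(x)\le k_j]\le\sigma_j\quad\text{for all $x\in V$}.\tag{$\mathrm R_j$}
\end{gather}

\begin{theorem}\label{thm:induction}
$(\mathrm E_j)$ holds for all $j\ge0$ and $(\mathrm R_j)$ holds for all $j\ge j_0$.
\end{theorem}

The theorem follows by induction from three propositions.

\begin{proposition}\label{prop:base}
$(\mathrm E_j)$ holds for $j\le j_0$, and $(\mathrm R_{j_0})$ holds.
\end{proposition}
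\begin{proposition}\label{prop:E}
Let $j>j_0$. If $(\mathrm R_j)$ holds and $(\mathrm E_i)$ holds for all $i<j$, then $(\mathrm E_j)$ holds.
\end{proposition}
\begin{proposition}\label{prop:R}
Let $j>j_0$. If $(\mathrm R_{j-1})$ holds and $(\mathrm E_i)$ holds for all $i<j$, then $(\mathrm R_j)$ holds.
\end{proposition}

\subsection{Averages Along Orbits and the Initial Scales}\label{sec:initial}

We first compare $t$ steps of an orbit with $t$ steps of a Markov chain. Let $W$ be an $i$-system with $i\le j_0$ and let $\pi\in\S_W$. Define $Qf:=A_W(f\circ\pi)$. This is the transition operator of the chain which moves from a cube $P$ to a uniform point of $\pi(P)$. It is doubly stochastic and $\CF_W$-measurable. Put
\[
  \hat g:=\frac1{t^2}\sum_{0\le a,a'<t}Q^{|a-a'|}g .
\]

\begin{lemma}\label{lem:average}
Let the law of $\pi$ be $2\eps$-regular for $W$, and let $\CH$ be a fixed family of at most $2^{|W|/b}$ functions from $W$ to $[-2,2]$. Then
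\[
 \E\max_{g\in\CH,\,X\subseteq W}\big(\langle X,g\rangle-t\nabla_\pi(X)\big)\le\frac\theta2|W|+\frac2\theta\,\E\max_{g\in\CH}\langle g,\hat g\rangle .
\]
\end{lemma}
\begin{proof}
We have $\langle X,g\rangle=\langle X\circ\pi^a,g\circ\pi^a\rangle\le\langle X,g\circ\pi^a\rangle+2a\nabla_\pi(X)$. Averaging over $0\le a<t$,
\[
 \langle X,g\rangle-t\nabla_\pi(X)\le F_g:=\Big\|\frac1t\sum_{0\le a<t}g\circ\pi^a\Big\| .
\]
A transposition alters at most $2t$ of the $t$-step orbits, so $F_g$ is $8t$-Lipschitz. Condition on $\CF_W$, and let $(\zeta_a)$ be the chain. By double stochasticity and the Cauchy--Schwarz inequality,
\[
 G_g:=\sum_{x\in W}\E\Big[\Big|\frac1t\sum_{0\le a<t}g(\zeta_a)\Big|\ \Big|\ \zeta_0=x\Big]\le\big(|W|\langle g,\hat g\rangle\big)^{1/2}\le\frac\theta8|W|+\frac2\theta\langle g,\hat g\rangle .
\]

Let $\nu$ be any $3\eps$-regular measure supported on the given coset. Let $x_0,\ldots,x_a$ be distinct, with $x_a$ in the cube $P$, and condition on $\pi x_l=x_{l+1}$ for $l<a$. Then $\pi x_a$ ranges over $\pi(P)\setminus\{x_1,\ldots,x_a\}$. For two such values $y,y'$, the map $\pi\mapsto\pi\circ(x_a\ \pi^{-1}y')$ respects the conditioning and is a bijection from $\{\pi x_a=y\}$ to $\{\pi x_a=y'\}$. Hence each value has conditional probability at least $e^{-3\eps}/|P|$.

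It follows that the orbit of $x_0$ follows any sequence of $t$ distinct sites with at least $e^{-3\eps t}$ times the probability that the chain does. The chain repeats a site in this time with probability at most $t^2/b$. The two laws are thus within $3\eps t+t^2/b$ in total variation, and
\[
  \E_\nu F_g\le G_g+2(3\eps t+t^2/b)|W| .
\]
Lemma~\ref{lem:tilt} with $\alpha'=\eps$ now gives
\[
 \E\big[\max_g(F_g-G_g)\mid\CF_W\big]\le\Big(6\eps t+\frac{2t^2}b+\frac{8t}{\eps b}\Big)|W|\le\frac{3\theta}8|W| .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:base}]
Let $V$ be a $j$-system, $j\le j_0$. Apply Lemma~\ref{lem:average} with $W=V$ to the functions $f-A_Vf$, where $f\colon V\to\{\pm1\}$ is constant on blocks. The maximum of $\langle X,g\rangle$ over this family is $\osc_V(X)$. For $a\ge1$ the function $Q^ag$ is constant on the cubes of $V$, hence orthogonal to $g$. Thus $\langle g,\hat g\rangle\le4|V|/t$, and $(\mathrm E_j)$ follows since $k_j\ge t$ and $8/(\theta t)\le\theta/2$.

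For $(\mathrm R_{j_0})$, induce on the cube containing $x$. This can only decrease $T(x)$, and all transpositions of the cube are now covered by regularity. Given the first $a$ steps of an orbit which has not yet returned, the next site takes one of $v_{j_0}-a$ values. By the bijection used above, their probabilities are within a factor $e^{2\eps}\le2$ of each other. Using \eqref{eq:dimension},
\[
 \P[T(x)\le k_{j_0}]\le\frac{2b\,k_{j_0}}{v_{j_0}-k_{j_0}}\le4t(3/4)^{j_0}\le\frac\sigma2 .\qedhere
\]
\end{proof}

\subsection{Rough Cubes}\label{sec:rough}

For the rest of Section~\ref{sec:induction} we fix $j>j_0$, a $j$-system $V$ of volume $N$ and an $\eps_j$-regular measure, and we assume $(\mathrm E_i)$ for all $i<j$.

A subcube $P$ is \emph{rough} for $X$ if $\osc_P(X)\ge3\theta|P|$. For an $i$-system $Z$ of subcubes, $i<j$, define
\[
 D(Z):=\max_{X\subseteq Z}\big(\osc_Z(X)-k_i\nabla_{\pi_Z}(X)\big)-2\theta|Z|,\qquad D(\varnothing):=0 .
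\]
By \eqref{eq:induce}, if all the cubes of $Z$ are rough for some $X\subseteq V$, then
\begin{equation}\label{eq:rough}
  \theta|Z|\le k_i\nabla_\pi(X)+D(Z).
\end{equation}
Set $\lambda_i:=(\eps_i-\eps_{i+1})/(2k_i)$ and $I_i:=\lambda_i\theta v_i$. Since $0.9\cdot2^d/6\ge6/5$,
\begin{equation}\label{eq:rate}
  I_i\ge(6/5)^iI_0,\qquad I_0=\frac{\theta\eps b}{20t}.
\end{equation}
In particular $I_0$ is as large as we wish, by the choice of $r$.

\begin{lemma}\label{lem:LD}
We have $\E[e^{\lambda_iD(Z)}\mid\CF_Z]\le e^{-I_i\#Z}$. Consequently, for every $i$-system $\CP$ of subcubes, the maximum of $D(Z)$ over the subfamilies $Z$ of $\CP$ has expectation at most $\theta N/I_i$.
\end{lemma}
\begin{proof}
Given $\CF_Z$, the law of $\pi_Z$ is $\eps_{i+1}$-regular by Fact~\ref{fact:induce}. As a function of $\pi_Z$, the quantity $D(Z)$ is $2k_i$-Lipschitz, and by $(\mathrm E_i)$ its mean is at most $-\theta|Z|$ under every $\eps_i$-regular measure. The first claim is thus Lemma~\ref{lem:tilt}. Summing it over $Z$ and using Jensen's inequality,
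\[
 \E\max_ZD(Z)\le\lambda_i^{-1}\log(1+e^{-I_i})^{\#\CP}\le\frac N{\lambda_iv_i}=\frac{\theta N}{I_i}.\qedhere
\]
\end{proof}

The next lemma concerns sets which divide few blocks. Its error term is small uniformly in $j$, although it draws on all lower scales.

\begin{lemma}\label{lem:domains}
Let $n=j-s$. There is a function $\Delta\ge0$ of $\pi$, with $\E\Delta\lesssim N/I_0$, such that for every $X\subseteq V$ some union $Y$ of cubes of $V$ satisfies
\[
  \|X-Y\|\lesssim K\big(\mix(X)+\theta^{-1}k_n\nabla_\pi(X)+\Delta\big).
\]
\end{lemma}
\begin{proof}
Let $P_0$ be an $n$-subcube. We claim that
\begin{equation}\label{eq:CZ}
 \|X-X_{P_0}\|_{P_0}\lesssim\|X-AX\|_{P_0}+\sum_{\substack{P\text{ dyadic in }P_0\\ P\text{ rough for }X}}|P| .
\end{equation}
Passing to the complement of $X$, we may assume that $X_{P_0}\le1/2$. The left-hand side is then at most $2|X\cap P_0|$. Take the maximal dyadic cubes in $P_0$ on which $X$ has density greater than $3/4$, and let $\CP$ consist of the maximal elements among their dyadic parents.

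A point of $X\cap P_0$ not covered by $\CP$ lies in a block of density at most $3/4$, so it contributes at least $1/4$ to $\|X-AX\|_{P_0}$. A cube $P\in\CP$ has $\frac342^{-d}<X_P\le\frac34$, and therefore
\[
 2^{-d-2}|P|\le2X_P(1-X_P)|P|=\|X-X_P\|_P\le\|X-AX\|_P+\osc_P(X).
\]
As $3\theta\le2^{-d-3}$, either $P$ is rough or $|P|\le2^{d+3}\|X-AX\|_P$. This proves \eqref{eq:CZ}.

Divide each cube of $V$ into its $(2K)^d$ dyadic $(n-1)$-cubes, and let $P_0$ range over the $n$-subcubes which are unions of these. The cubes $P_0$ fall into $2^d$ families of disjoint cubes. For each family and each $i\le n$, apply Lemma~\ref{lem:LD} to the dyadic $i$-cubes of the family, and let $\theta\Delta$ be the sum of all the resulting maxima. Then $\E\Delta\lesssim N/I_0$ by \eqref{eq:rate}. From \eqref{eq:rough} and \eqref{eq:CZ},
\[
 \sum_{P_0}\|X-X_{P_0}\|_{P_0}\lesssim\mix(X)+\theta^{-1}k_n\nabla_\pi(X)+\Delta .
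\]

A function on a grid of side $2K$ is at $\ell^1$ distance at most $CK$ times its $\ell^1$ gradient from its mean, as one sees by joining each pair of sites by a coordinate path. Apply this to the densities of $X$ in the $(n-1)$-cubes. Any two adjacent ones lie in a common $P_0$, so
\[
 \|X-A_VX\|\lesssim K\sum_{P_0}\|X-X_{P_0}\|_{P_0}.
\]
Finally, let $Y$ be the union of the cubes of $V$ on which $X$ has density at least $1/2$. Then $\|X-Y\|\le\|X-A_VX\|$.
\end{proof}

\subsection{The Equidistribution Step}\label{sec:E}

In this section we assume $(\mathrm R_j)$ and prove Proposition~\ref{prop:E}. Let $n=j-s$ and $\rho=1/k_n$. Keep each block of $V$ with probability $\rho$, independently of the other blocks and of $\pi$, and let $W$ be the $0$-system of the kept blocks. For a union $S$ of blocks of $W$ write $\partial S:=\nabla_{\pi_W}(S)$. The proposition is derived from an isoperimetric inequality for $\pi_W$.

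\begin{lemma}\label{lem:iso}
There are a number $K'\lesssim s^2K/(\beta\theta)$ and a function $\Gamma\ge0$ of $(\pi,W)$, with $\E\Gamma\le3\beta\rho N$, such that for every union $S$ of blocks of $W$ some union $Y$ of cubes of $V$ satisfies
\[
  \|S-Y\|_W\le K'\,\partial S+\Gamma .
\]
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:E}]
Given $W$, take all functions $W\to\{\pm1\}$ which are constant on blocks, and subtract from each its mean on $W\cap P$, for every cube $P$ of $V$. Let $\CH$ be the resulting family. We apply Lemma~\ref{lem:average} to $\CH$ and $\pi_W$, whose law is $2\eps$-regular for $W$.

Let $g\in\CH$ and $f=\hat g$. Then $f$ is constant on blocks and $|f|\le2$. The coefficient of $Q^ag$ in $f$ is $1/t$ for $a=0$ and $2(t-a)/t^2$ for $1\le a<t$. This sequence rises from $0$ to at most $2/t$ and falls back to $0$, so $|f-Qf|\le8/t$. As $f=Af$,
\[
 \|f\circ\pi_W-f\|_2^2=2\langle f,f-Qf\rangle\le32|W|/t,\qquad\text{whence}\qquad \nabla_{\pi_W}(f)\le6|W|/\sqrt t .
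\]
The function $g$ is orthogonal on $W$ to every union of cubes of $V$. Lemma~\ref{lem:iso} thus gives $\langle g,S\rangle\le2(K'\partial S+\Gamma)$ for each level set $S=\{f>u\}$. Integrating over $u\in[-2,2]$,
\[
 \langle g,\hat g\rangle\le2K'\nabla_{\pi_W}(f)+8\Gamma\le12K'|W|/\sqrt t+8\Gamma .
\]
By Lemma~\ref{lem:average}, \eqref{eq:induce} and the choice of $\beta$ and $s$,
\begin{equation}\label{eq:sampled}
 \E\max_{g\in\CH,\,X\subseteq V}\big(\langle X,g\rangle_W-t\nabla_\pi(X)\big)\le\Big(\frac\theta2+\frac{24K'}{\theta\sqrt t}+\frac{48\beta}\theta\Big)\rho N\le\frac{3\theta}4\rho N .
\end{equation}

Now let $X$ attain the maximum in $(\mathrm E_j)$, chosen as a function of $\pi$ alone, and put $u=AX-A_VX$. Let $g\in\CH$ be obtained from the sign of $u$. Then $\langle u,g\rangle_W=\langle X,g\rangle_W$, and so
\[
  \|u\|_W\le\langle X,g\rangle_W+\sum_{P}\Big|\sum_{x\in W\cap P}u(x)\Big|,
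\]
where $P$ runs over the cubes of $V$. Given $\pi$, the left-hand side has mean $\rho\osc_V(X)$, while each inner sum has mean zero and variance at most $\rho bv_j$. The last term therefore has mean at most $\rho N(bk_n/v_j)^{1/2}\le\theta\rho N/4$, by \eqref{eq:dimension}. Combining this with \eqref{eq:sampled} and dividing by $\rho$,
\[
  \E\big[\osc_V(X)-tk_n\nabla_\pi(X)\big]\le\theta N .
\]
Since $tk_n=5^sk_n\le k_j$, this proves $(\mathrm E_j)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:iso}]
We extend $S$ along orbits to a subset of $V$, show that the extension divides few blocks, and apply Lemma~\ref{lem:domains}.

\smallskip\noindent{\bf The extension:} For $x\in V$ put
\[
 a^-(x):=\inf\{a\ge0\mid\pi^{-a}x\in W\},\qquad a^+(x):=\inf\{a\ge1\mid\pi^ax\in W\}.
\]
Define $X(x):=S(\pi^{-a^-(x)}x)$ if $a^-(x)<\infty$, and $X(x):=0$ otherwise. Thus $X$ is constant on each \emph{excursion} $\{\pi^aw\mid0\le a<a^+(w)\}$, $w\in W$, and $\nabla_\pi(X)=\partial S$.

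Let $m:=s^2k_n\le k_j$. Call $x$ \emph{near} if $a^-(x)<m$ and $a^+(x)\le m$, and let $U$ be the number of sites which are not near. A window $y,\pi y,\ldots,\pi^{m-1}y$ meets at least as many blocks as it has entries $z$ with $T(z)>m$, since each such entry is the last one in its block. By $(\mathrm R_j)$, the expected number of windows with fewer than $m/2$ such entries is at most $2\sigma N$. Any other window avoids $W$ with probability at most $(1-\rho)^{m/2}$. Hence
\begin{equation}\label{eq:U}
  \E U\le2\big(2\sigma+e^{-s^2/2}\big)N .
\end{equation}

\smallskip\noindent{\bf Few blocks are divided:} Fix $W$ and $S$. Let $b\cdot\mix'(S)$ count the ordered pairs $x,y$ of near sites in a common block with $X(x)\ne X(y)$. Then $\mix(X)\le\mix'(S)+2U$. Call a near site $x$ \emph{crossing} if $X(x)\ne S(\pi^{a^+(x)}x)$. There are at most $m\,\partial S$ crossing sites.

The sites of a pair counted by $\mix'(S)$ lie on different excursions. In $\pi\circ(x\,y)$ the site $x$ keeps its past, back to $W$, and receives the future of $y$. So either $y$ is crossing for $\pi$, or $x$ is crossing for $\pi\circ(x\,y)$. For every $\frac12$-regular $\nu$ we deduce, by summing over pairs, that
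\[
 \E_\nu\mix'(S)\le(1+e^{1/2})\,m\,\E_\nu\partial S\le3m\,\E_\nu\partial S .
\]
A transposition changes at most two values of $\pi_W$. It affects the nearness of $x$, or the value of $X$ at a near site $x$, for at most $4m$ sites $x$. Hence $\mix'(S)-3m\,\partial S$ is $14m$-Lipschitz. Let $\Delta'\ge0$ be its maximum over the $2^{|W|/b}$ choices of $S$. Lemma~\ref{lem:tilt} with $\alpha'=1/4$ gives
\begin{equation}\label{eq:Delta1}
  \E\Delta'\le40m\,\E|W|/b=40s^2N/b .
\end{equation}
By Lemma~\ref{lem:domains}, for every $S$ there is a union $Y$ of cubes of $V$ with
\begin{equation}\label{eq:XY}
  \|X-Y\|_V\lesssim K\big(\theta^{-1}m\,\partial S+\Delta+\Delta'+U\big).
\end{equation}

\smallskip\noindent{\bf Returning to $W$:} Let $h:=\lceil\beta k_n\rceil\le2\beta k_n$ and
\[
  \varphi_Y(x):=\frac1h\sum_{0\le a<h}|Y(\pi^ax)-Y(x)|\in[0,1].
\]
Let $U'$ be the number of $x\in W$ with $a^+(x)<h$. For the other $x\in W$ we have $X(\pi^ax)=S(x)$ when $0\le a<h$, and all these sites $\pi^ax$ are distinct. Therefore
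\[
  \|S-Y\|_W\le U'+h^{-1}\|X-Y\|_V+\|\varphi_Y\|_W .
\]
If $T(x)\ge h$ then the sites $\pi x,\ldots,\pi^{h-1}x$ lie outside the block of $x$. Thus $(\mathrm R_j)$ gives $\E U'\le\rho N(\sigma+\rho h)\le\rho N(\sigma+2\beta)$. Also, by the triangle inequality,
\[
 \|\varphi_Y\|_V\le2\|X-Y\|_V+h\,\partial S .
\]
Let $\Delta''\ge0$ be the maximum of $\|\varphi_Y\|_W-2\rho\|\varphi_Y\|_V$ over all $2^{N/v_j}$ unions $Y$ of cubes of $V$. Since $e^u-1\le2u$ on $[0,1]$, independence of the blocks gives
\[
 \E\big[\exp\big((\|\varphi_Y\|_W-2\rho\|\varphi_Y\|_V)/b\big)\,\big|\,\pi\big]\le1
\]
for each $Y$, and hence $\E\Delta''\le bN/v_j$. Collecting the last estimates,
\[
 \|S-Y\|_W\le U'+\Delta''+\frac{5\rho}\beta\|X-Y\|_V+\partial S .
\]
Inserting \eqref{eq:XY} proves the required inequality, with $\Gamma:=U'+\Delta''+C\rho K\beta^{-1}(\Delta+\Delta'+U)$. By \eqref{eq:dimension}, \eqref{eq:U}, \eqref{eq:Delta1} and the choice of parameters,
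\[
 \frac{\E\Gamma}{\rho N}\le2\beta+\sigma+t(3/4)^{j}+\frac{CK}\beta\Big(\frac1{I_0}+\frac{s^2}b+\sigma+e^{-s^2/2}\Big)\le3\beta .\qedhere
\]
\end{proof}

\subsection{The Return Step}\label{sec:R}

In this section we prove Proposition~\ref{prop:R}. Fix $x$ and let $B$ be its block. Inducing on the cube which contains $x$ can only decrease $T(x)$, so we may assume that $V$ is a single $j$-cube. Put $k:=k_{j-1}$. Applying $(\mathrm R_{j-1})$ to the dyadic $(j-1)$-cubes of $V$, it suffices to show that
\begin{equation}\label{eq:window}
  \P[k<T(x)\le6k]\le j^{-2}.
\end{equation}
We cut a returning orbit into $J$ or so pieces by transpositions, and show that such chains of pieces seldom close up. Set
\[
 J:=\lceil\sqrt j\,\rceil,\qquad \kappa:=\lfloor k/(8J)\rfloor,\qquad n:=\lfloor0.95j\rfloor .
\]
Since $8^{0.95}>7$ and $j_0$ is large,
\begin{equation}\label{eq:scales}
 \kappa\ge\frac k{9J},\qquad \kappa\ge4Jb,\qquad \frac{4k_n}{\theta\kappa}\le\sqrt\theta,\qquad v_n\ge7^j,\qquad 6k\le\sqrt\theta\,v_n .
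\end{equation}
An \emph{arc} is a set $\{y,\pi y,\ldots,\pi^{\kappa-1}y\}$ of $\kappa$ distinct sites, and a set is \emph{long} if it is a union of arcs. Let $\CG$ be the event that
\[
 \langle X,AX\rangle\le(2^d+5)\sqrt\theta\,|X|\quad\text{for every long $X$ with $|X|\le\sqrt\theta\,v_n$.}
\]
Define an operator $\M$ by
\[
 \M f(y):=\frac1\kappa\sum_{a\ge1}e^{-a/\kappa}f(\pi^ay)\quad\text{if $|\CC_y|\ge\kappa$},\qquad \M f(y):=0\quad\text{otherwise},
\]
and put $\Psi:=\kappa\cdot\big(\M(A\M)^JB\big)(x)$.

\begin{lemma}\label{lem:dilute}
$\P[\CG^{\mathsf c}]\le e^{-j^2/4}$.
\end{lemma}
\begin{lemma}\label{lem:Psi}
Always $\Psi\le2b$, and on $\CG$ we have $\Psi\lesssim b\big((C\theta^{1/8})^{J-1}+\theta^{-1/4}\sqrt{\kappa/v_n}\,\big)$.
\end{lemma}
\begin{lemma}\label{lem:switch}
$\P[\{k<T(x)\le6k\}\cap\CG]\le C^J\,\E\Psi$.
\end{lemma}

\begin{proof}[Proof of Proposition~\ref{prop:R}]
The constants in the lemmas depend only on $d$. As $\theta$ is small and $\kappa/v_n\le t(6/7)^j$, the three lemmas give
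\[
 \P[k<T(x)\le6k]\lesssim b\,2^{-J}+b\,C^J\Big(\theta^{-1/4}\sqrt t\,(6/7)^{j/2}+e^{-j^2/4}\Big).
\]
This implies \eqref{eq:window} for all $j>j_0$, by the choice of $j_0$.
\end{proof}

It remains to prove the lemmas. Rough cubes do occur at small scales, so the point of the first proof is that a long set cannot pass through too many of them.

\begin{proof}[Proof of Lemma~\ref{lem:dilute}]
For $1\le i\le n$ put $\eta_i:=2^{-i}\sqrt\theta$ and $u_i:=\max\{1,\eta_i\kappa/v_i\}$. If $i\ge\sqrt j$ then $I_i\ge j^2$ by \eqref{eq:rate}, and if $i<\sqrt j$ then $u_i\ge j^2$. Thus, as $j_0$ and $r$ are large,
\begin{equation}\label{eq:entropy}
  I_iu_i\ge j^2\ge4\log N,\qquad 4e\,v_i^2/\eta_i\le e^{I_i/4}.
\end{equation}

Call a family $Z$ of $a\ge1$ dyadic $i$-cubes \emph{traceable} if its cubes can be arranged in a rooted forest with at most $a/u_i$ roots so that the following holds. For each non-root $P$ there is a site $y$ in the parent of $P$ with $\pi_Z(y)\in P$, and the return times to $Z$ of these sites sum to at most $|Z|/\eta_i$. Permuting the images of $\pi$ within each cube of $Z$ only changes which sites $y$ are used. Hence traceability of $Z$ is $\CF_Z$-measurable.

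Given $\pi$, a traceable family of $a$ cubes is determined by a plane forest, the root cubes, and a site and a return time for each non-root. There are at most $4^a$ forests and at most $(ev_i/\eta_i)^a$ sequences of return times. By \eqref{eq:entropy}, the number of such families is at most
\[
  N^{a/u_i}\,(4e\,v_i^2/\eta_i)^a\le e^{I_ia/2}.
\]
On the other hand, $\P[D(Z)>0\mid\CF_Z]\le e^{-I_ia}$ by Lemma~\ref{lem:LD}. A traceable family has a root, so $a\ge u_i$. The probability that some traceable $Z$ has $D(Z)>0$ is therefore at most
\[
  \sum_{i=1}^n\sum_{a\ge u_i}e^{-I_ia/2}\le2je^{-j^2/2}\le e^{-j^2/4}.
\]
Assume that this does not happen. We show that $\CG$ holds.

Let $X$ be long, with $|X|\le\sqrt\theta\,v_n$. It splits into at most $|X|/\kappa$ disjoint orbit segments, so $\nabla_\pi(X)\le2|X|/\kappa$. Let $Z_i$ be the family of dyadic $i$-cubes which are rough for $X$. Each of them meets $X$.

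Suppose that $|Z_i|>\eta_i|X|$. Run through the segments one after another. When a cube of $Z_i$ is met for the first time, attach it to the cube of the previous visit to $Z_i$ in the same segment, and make it a root if there is no such visit. The forest has at most $|X|/\kappa$ roots and the return times sum to at most $|X|$. Hence $Z_i$ is traceable and $D(Z_i)\le0$. By \eqref{eq:rough}, in all cases $|Z_i|\le\eta_i|X|+\theta^{-1}k_i\nabla_\pi(X)$. Using \eqref{eq:scales},
\begin{equation}\label{eq:fewrough}
  \sum_{i=1}^n|Z_i|\le2\sqrt\theta\,|X| .
\end{equation}

Put $u=AX$, so that $\langle X,AX\rangle=\|u\|_2^2$. The density of $X$ in each dyadic $n$-cube is at most $\sqrt\theta$. Inside these cubes, take the maximal dyadic cubes $P$ with $X_P>\sqrt\theta$. They satisfy $X_P\le2^d\sqrt\theta$, and $u\le\sqrt\theta$ outside them. If such a cube is not rough then
\[
 \sum_{y\in P}u(y)^2\le X_P|X\cap P|+\osc_P(X)\le(2^d+3)\sqrt\theta\,|X\cap P| .
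\]
Blocks are never rough, and the rough cubes contribute at most their volume, which is bounded by \eqref{eq:fewrough}. Thus $\|u\|_2^2\le(2^d+5)\sqrt\theta\,|X|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:Psi}]
The matrix $\M$ has non-negative entries bounded by $2/\kappa$, and row and column sums at most $1$. In particular it contracts both $\|\cdot\|$ and $\|\cdot\|_2$, and $\Psi\le2b$.

Assume $\CG$. Let $\varphi\ge0$ be a function whose level sets $\{\varphi>u\}$, $u\ge0$, are long and have size at most $\sqrt\theta\,v_n$. Then
\[
 \sum_{y,z}A(y,z)\min\{\varphi(y),\varphi(z)\}^2=\int_0^\infty\big\langle\{\varphi^2>u\},A\{\varphi^2>u\}\big\rangle\,du\lesssim\sqrt\theta\,\|\varphi\|_2^2 .
\]
Write $\varphi(y)\varphi(z)$ as a minimum times a maximum and use the Cauchy--Schwarz inequality. This gives $\|A\varphi\|_2^2=\langle\varphi,A\varphi\rangle\lesssim\theta^{1/4}\|\varphi\|_2^2$.

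Now let $f\ge0$ and $f^*(y):=\max_{0\le a<\kappa}\M f(\pi^ay)$. The level sets of $f^*$ are long, and $\M f\le f^*\le e\,\M f$. With $u_0:=e\|f\|/(\sqrt\theta\,v_n)$, Markov's inequality shows that the previous bound applies to $\varphi=(f^*-u_0)_+$. Also $\|\min\{f^*,u_0\}\|_2^2\le eu_0\|f\|$. Therefore
\begin{equation}\label{eq:contract}
  \|A\M f\|_2\le\|Af^*\|_2\le C\theta^{1/8}\|f\|_2+\frac{e\|f\|}{\theta^{1/4}\sqrt{v_n}} .
\end{equation}
The functions $f_l:=(A\M)^lB$ satisfy $\|f_l\|\le b$. Moreover $f_1\le2b/\kappa$, so $\|f_1\|_2\le b\sqrt{2/\kappa}$. Iterating \eqref{eq:contract}, where $C\theta^{1/8}\le1/2$,
\[
  \|f_J\|_2\le(C\theta^{1/8})^{J-1}b\sqrt{2/\kappa}+\frac{2eb}{\theta^{1/4}\sqrt{v_n}} .
\]
Each row of $\M$ has Euclidean norm at most $\sqrt{2/\kappa}$, so $\Psi\le\sqrt{2\kappa}\,\|f_J\|_2$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:switch}]
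Let $\pi\in\CG$ have $T=T(x)\in(k,6k]$. The set $\Pi:=\{x,\pi x,\ldots,\pi^{T-1}x\}$ has $T$ elements and is long, and $|\Pi|\le\sqrt\theta\,v_n$ by \eqref{eq:scales}. Call a time $0\le a<T$ \emph{free} if at most half of the block of $\pi^ax$ belongs to $\Pi$. The number of other times is at most $2\langle\Pi,A\Pi\rangle\le k/10$, since $\theta$ is small.

Consider the $4J-1$ windows $((2w-1)\kappa,2w\kappa]$, $1\le w\le4J-1$. At most $k/(5\kappa)<2J$ of them contain fewer than $\kappa/2$ free times. In each of the first $J$ remaining windows choose a free time, obtaining $a_1<\cdots<a_J$, in such a way that the sites $z_l:=\pi^{a_l}x$ lie in distinct blocks. There are at least $\kappa/2-Jb\ge\kappa/4$ choices for each $a_l$. Next choose $z_l'\notin\Pi$ in the block of $z_l$, in at least $b/2$ ways, and put
\[
  \tilde\pi:=\pi\circ(z_1\,z_1')\circ\cdots\circ(z_J\,z_J').
\]
Regularity gives $\P[\pi]\le2^J\,\P[\tilde\pi]$.

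The permutation $\tilde\pi$ agrees with $\pi$ on $\Pi\setminus\{z_1,\ldots,z_J\}$, and $\tilde\pi z_l'=\pi z_l$. Hence
\[
 \tilde\pi^{a_1}x=z_1,\qquad \tilde\pi^{a_{l+1}-a_l}z_l'=z_{l+1}\quad(1\le l<J),\qquad \tilde\pi^{T-a_J}z_J'\in B .
\]
Each of these $J+1$ paths begins with $\kappa$ distinct sites, so it lies on a cycle of $\tilde\pi$ of length at least $\kappa$. Expand $\Psi(\tilde\pi)$ as a sum over the $J+1$ step counts coming from $\M$ and the $J$ sites coming from $A$. Our choices specify one term of this sum, of value
\[
 \kappa^{-J}b^{-J}e^{-T/\kappa}\ge(e^{54}\kappa b)^{-J}.
\]
The permutation $\tilde\pi$ and this term determine the sites $z_l,z_l'$, and hence $\pi$ and the choices made. Summing over $\pi$ and over the choices,
\[
  \P[\{k<T(x)\le6k\}\cap\CG]\cdot\Big(\frac{\kappa b}8\Big)^J(e^{54}\kappa b)^{-J}\le2^J\,\E\Psi .\qedhere
\]
\end{proof}

\section{Main Theorems}\label{sec:main}

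We use the following classical facts, see \cite{ABT03}. As $b\to\infty$, the ordered cycle lengths of a uniform permutation of $b$ points, divided by $b$, converge in distribution to $(\xi_i)$. The convergence holds in $\ell^1$, since all these sequences have sum one. Moreover, $\E\sum_i\xi_i\mathbf 1\{\xi_i\le u\}=u$ for $0\le u\le1$.

\subsection{Universality and the Poisson-Dirichlet Law}

\begin{proof}[Proof of Theorem~\ref{thm:universal}]
Choose the parameters as in Section~\ref{sec:prelim}. We may take $b$ so large that the normalized cycle lengths of a uniform permutation of $b$ points can be coupled with $(\xi_i)$ at expected $\ell^2$ distance at most $\theta$. Let $\gamma:=\min\{\eps,\theta/b\}/(2dR)$ and let $L$ be large.

A transposition $(x\,y)$ with $|x-y|_\infty<R$ is a product of fewer than $2dR$ adjacent ones. By \eqref{eq:induce}, the law of $\pi_P$ is thus $\min\{\eps,\theta/b\}$-regular for each cube $P\subseteq\Lambda$. If $X$ is a union of cycles of $\pi$ then $\nabla_{\pi_P}(X\cap P)=0$, so Theorem~\ref{thm:induction} gives
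\begin{equation}\label{eq:onecube}
  \E\max_X\osc_P(X)\le\theta|P|,
\end{equation}
where the maximum is over all unions of cycles.

Let $\Lambda'$ be the union of the blocks contained in $\Lambda$. It is a box of side $L'=r\lfloor L/r\rfloor$. Take $n$ with $L'/4<2^nr\le L'/2$. We can cover $\Lambda'$ by at most $8^d$ $n$-cubes inside it, any two of which are joined by a chain where consecutive cubes share at least half of their volume. For consecutive cubes,
\[
 \tfrac12|P|\,|X_P-X_{P'}|\le\osc_P(X)+\osc_{P'}(X).
\]
Also $|X_{\Lambda'}-X_\Lambda|\le dr/L\le\theta$. Hence \eqref{eq:onecube} implies
\begin{equation}\label{eq:LRO}
  \E\max_X\frac1{|\Lambda'|}\|AX-X_\Lambda\|_{\Lambda'}\lesssim\theta .
\end{equation}

Now form $X$ by including each cycle independently with probability $1/2$. Given $\pi$, for each block $B$,
\[
 \E\big[|X_B-X_\Lambda|\,\big|\,\pi\big]\ge\E\big[(X_B-X_\Lambda)^2\,\big|\,\pi\big]=\frac14\sum_{\CC}\Big(\frac{|\CC\cap B|}b-\frac{|\CC|}{L^d}\Big)^2,
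\]
where the sum is over the cycles of $\pi$. By \eqref{eq:LRO} there is a deterministic block $B$ for which the last sum has expectation at most $C\theta$. The non-zero numbers $|\CC\cap B|$ are the cycle lengths of $\pi_B$, and sorting two sequences does not increase their $\ell^2$ distance. The sequence $p_i:=\ell_i/L^d$ is therefore at expected $\ell^2$ distance at most $C\sqrt\theta$ from the normalized cycle lengths of $\pi_B$.

Any two permutations of $B$ differ by fewer than $b$ transpositions, so their probabilities are within a factor $e^\theta$. The law of $\pi_B$ is thus within $\theta$ of uniform in total variation. Composing the couplings, we obtain one in which $\E\|p-\xi\|_2\lesssim\sqrt\theta$. Both sequences have sum one, so for every $m$,
\[
  \sum_i|p_i-\xi_i|=2\sum_i(\xi_i-p_i)_+\le2\sqrt m\,\|p-\xi\|_2+2\sum_{i>m}\xi_i .
\]
The expectation of the right-hand side is at most $\delta$ if $m$ is large and then $\theta$ is small.
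\end{proof}

Theorem~\ref{thm:pd} is an immediate consequence, as $\mu_{\Lambda,q_L}$ is $\log(1/q_L)$-smooth.

\subsection{The Phase Transition}

\begin{proof}[Proof of Theorem~\ref{thm:transition}]
{\bf Part (i):} For each $\pi$ fix a shortest word in adjacent transpositions. Let $V_x$ be the component of $x$ in the graph formed by the edges of the word, and let $m_x$ be the number of letters inside $V_x$. These letters commute with the others. Hence $\pi=\pi'\circ\pi''$, where $\pi'$ is supported on $V_x$ and
\[
 |\pi''|\le|\pi|-m_x,\qquad \sum_y|\pi'y-y|_1\le2m_x,\qquad |\CC_x|\le|V_x|\le m_x+1 .
\]
Given $m_x=m\ge1$, there are at most $C^m$ choices for the connected set $V_x$, and then at most $e^{2m}(\sum_{z\in\Z^d}e^{-|z|_1})^{m+1}$ choices for $\pi'$. Since $\mu_{\Lambda,q}[\pi]\le q^m\mu_{\Lambda,q}[\pi'']$, summing over $\pi'$ and $\pi''$ gives $\P[m_x=m]\le(Cq)^m$. The claim follows for small $q$.

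\smallskip\noindent{\bf Part (ii):} Choose $\gamma$ and $L_0$ so that Theorem~\ref{thm:universal} holds for $2\gamma$-smooth measures with $\delta/8$ in place of $\delta$. We prove the bound for every $\gamma$-smooth measure, so one may take $q_1=e^{-\gamma}$. Put
\[
  F:=\sum_i\psi(\ell_i/L^d),\qquad \psi(u):=u\Big(1-\frac u{2a}\Big)_+ .
\]
A transposition merges two cycles or splits one, and $0\le\psi\le a/2$, so $F$ is $a$-Lipschitz. The function $\psi$ has slope at most $1$ in absolute value and satisfies $\psi(u)\le u\mathbf 1\{u\le2a\}$. Hence $\E_\nu F\le\delta/8+2a\le\delta/4$ for every $2\gamma$-smooth $\nu$. On the event in the statement we have $F\ge\delta/2$. By Lemma~\ref{lem:tilt} and Markov's inequality, its probability is at most $e^{-\gamma\delta/(4a)}$.
\end{proof}

The Mallows model on the torus $(\Z/L\Z)^d$ is defined in the same way, using the edges of the torus. It is translation invariant, and is $\log(1/q)$-smooth as a measure on $\S_\Lambda$.

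\begin{corollary}[Infinite Cycles]\label{cor:infinite}
Let $d\ge3$, $\delta>0$, and let $q<1$ be sufficiently close to $1$. As $L\to\infty$, the Mallows model on the torus has subsequential local limits which are random bijections of $\Z^d$. In each of them the origin lies on an infinite cycle with probability at least $1-\delta$.
\end{corollary}
\begin{proof}
The total displacement of $\pi$ is at most $2|\pi|$ and the normalizing constant is at least $1$. Hence
\[
 \E q^{-|\pi|/2}\le\sum_\pi q^{|\pi|/2}\le\Big(\sum_{z\in\Z^d}q^{|z|_1/4}\Big)^{L^d}.
\]
By Jensen's inequality and translation invariance, the distances from $0$ to $\pi0$ and to $\pi^{-1}0$ have bounded expectations. The pair $(\pi,\pi^{-1})$ is therefore tight, and its limits are mutually inverse maps of $\Z^d$. The proof of Theorem~\ref{thm:transition}(ii), with $\delta/2$ in place of $\delta$, gives $\P[|\CC_0|\le aL^d]\le\delta$ for some $a>0$ and all large $L$. So in every limit $\P[|\CC_0|\le m]\le\delta$ for all $m$.
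\end{proof}

\section{Discussion and Open Questions}\label{sec:discussion}

We have shown that in three and more dimensions a weak bias of any form leaves a random permutation with macroscopic cycles. We close with some questions which our arguments do not settle.

\medskip
\textbf{The limit law at fixed $q$.} For fixed $q$ near $1$, we prove only that the normalized cycle lengths are close to the Poisson-Dirichlet law. It is natural to conjecture that they converge to $m(q)(\xi_1,\xi_2,\ldots)$, where $m(q)$ is the density of vertices on long cycles. The Ewens example shows that a proof must use more than smoothness. We also do not know whether a single critical value of $q$ separates the two regimes of Theorem~\ref{thm:transition}.

\medskip
\textbf{Two dimensions.} The induction needs the time scale to grow faster than the square of the length scale and more slowly than the volume, which is impossible when $d=2$. One expects the planar Mallows model to have no macroscopic cycles at any fixed $q<1$. This part of the question of \cite{GP18} remains open.

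\medskip
\textbf{Other graphs.} Theorem~\ref{thm:universal} applies to the Mallows model on any graph containing a box of dimension at least three as a spanning subgraph. The lattice enters the induction through dyadic decompositions, volume growth and a Poincar\'e inequality. It would be interesting to know whether a uniform heat kernel bound of dimension greater than two is enough.

\end{document}
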